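\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cub}{\mathfrak{U}}
\newcommand{\dist}{\mathfrak{d}}
\newcommand{\env}{\mathfrak{a}}
\newcommand{\BL}{\mathcal{B}}
\newcommand{\ui}{\mathring{u}}
\newcommand{\wb}{w_{\mathrm{b}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ai}{Ai}

\title[The birth of tygers]{The birth of tygers in Galerkin-truncated Burgers at nondegenerate shock formation}
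\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Fourier--Galerkin truncation of the inviscid Burgers equation at wavenumber $K$, up to the time of the first shock.
Ray, Frisch, Nazarenko, and Matsumoto observed that the truncated solution then carries localized oscillations, called tygers, far from the singularity.
They predicted an amplitude $K^{-2/3}$ and a width $K^{-1/3}$.
We prove these laws for generic smooth data.
All tygers share one universal profile, which is radiated by an ancient solution of the truncated equation on the line.
We determine their positions and their shares of the radiated energy.
We also show that the error of the scheme is of exact order $K^{-5/6}$ in $L^2$ and $K^{-1/3}$ in $L^\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Let $P_K$ be the projection onto the Fourier modes $|k|\le K$ on the circle $\TT=\R/2\pi\mathbb{Z}$.
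Our subject is the Galerkin-truncated Burgers equation
\begin{equation}\label{eq:trunc}
 \partial_t v^K+P_K\big(v^K\partial_x v^K\big)=0,\qquad v^K=P_Kv^K,
\end{equation}
in the limit $K\to\infty$. This is the basic spectral scheme for
\begin{equation}\label{eq:Burgers}
 \partial_t u+u\,\partial_x u=0 .
\end{equation}
Solutions of \eqref{eq:Burgers} form shocks and then lose energy.
Equation \eqref{eq:trunc} is a system of ODEs that conserves energy, so it can do neither.
The two evolutions must therefore separate when the first shock appears.
Surprisingly, the separation is not confined to the shock: it also occurs at distant points where $u$ is perfectly smooth.
We give a rigorous description of this effect.

\subsection{Background}
Truncated inviscid equations go back to Lee \cite{Lee}, who predicted that they relax to an equipartition of energy among their modes.
Majda and Timofeyev \cite{MT} observed this relaxation in \eqref{eq:trunc}.
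In numerical analysis it is known that $v^K\to u$ faster than any power of $K$ while $u$ remains smooth, and that $v^K$ does not converge to the entropy solution once shocks are present \cite{Tadmor,BT}.
The first of these results degenerates at the shock time, and the second says nothing about how convergence is lost.

Ray, Frisch, Nazarenko, and Matsumoto \cite{RFNM} discovered the mechanism numerically.
Shortly before the first shock, packets of oscillations of wavelength $2\pi/K$ appear at points where the fluid has positive strain and moves with the same velocity as the nascent shock.
They named these packets \emph{tygers} and attributed them to a resonance with the waves created by the truncation.
Tygers later spread and thermalize the flow.
The main quantitative prediction of \cite{RFNM} is that, at the shock time,
\begin{equation}\label{eq:laws}
 \text{amplitude}\asymp K^{-2/3},\qquad \text{width}\asymp K^{-1/3}.
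\end{equation}
It rests on simulations, a phase-mixing argument, and a linearized model.
To our knowledge, neither \eqref{eq:laws} nor the existence of tygers has been proved.

We prove both by adapting an idea of Chaturvedi and Graham \cite{CG}, who treated the vanishing viscosity limit at shock formation.
They magnify the first singularity under the scaling $(\lambda^2t,\lambda^3x,\lambda u)$, find there an ancient solution of the regularized equation with a cubic far field, and match it to an outer solution.
Their errors are controlled because the bound $|\partial_xu|\lesssim|t|^{-1}$ permits only polynomial growth.
We use each of these ingredients.
The new difficulty is that $P_K$ is strongly nonlocal.
Our inner solution radiates, and our outer problem is a Wiener--Hopf equation that carries the radiation across the circle.

\subsection{Setup}
We assume the following of the initial data $\ui\colon\TT\to\R$.
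\begin{enumerate}[label=(H\arabic*),leftmargin=4em,itemsep=3pt]
\item\label{H1} $\ui$ is smooth.
\item\label{H2} $\ui'$ attains its minimum at a single point, and $\ui'''>0$ there.
\end{enumerate}
We start time at $t_0\coloneqq(\min\ui')^{-1}<0$ and set $u(t_0,\cdot)=\ui$ and $v^K(t_0,\cdot)=P_K\ui$.
The first singularity then occurs at $t=0$.
Both equations are invariant under translations, Galilean boosts, and the scaling $u\mapsto\lambda u(\lambda t,x)$.
So we may normalize:
\begin{enumerate}[resume*]
\item\label{H3} The minimum is at $x=0$, with $\ui(0)=0$ and $t_0^4\,\ui'''(0)=6$.
\end{enumerate}
Now the shock is born at rest at the origin. Our last hypothesis, like \ref{H2}, is generic.
\begin{enumerate}[resume*]
\item\label{H4} All zeros of $\ui$ are simple.
\end{enumerate}
Label the zeros $0=x_0<x_1<\dots<x_{2n-1}<2\pi$, so that $n\ge1$.
They do not move under \eqref{eq:Burgers}.
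Let $u_*\coloneqq u(0,\cdot)$, and for $j\ge1$ let
\[
 z_j\coloneqq e^{ix_j},\qquad s_j\coloneqq u_*'(x_j).
\]
The strain $s_j$ is positive for odd $j$ and negative for even $j$. For odd $j$, define
\begin{equation}\label{eq:theta}
 \theta_j\coloneqq\prod_{\substack{l\text{ odd}\\ l\ne j}}\frac{|1-z_l|}{|z_j-z_l|}\ \prod_{\substack{l\text{ even}\\ l\ge2}}\frac{|z_j-z_l|}{|1-z_l|}>0 .
\end{equation}
We will see that $\sum_j\theta_j=1$.
For sinusoidal data, $n=1$, $x_1=\pi$, and $\theta_1=1$.

The truncation is felt at the length $1/K$. This suggests the inner coordinates
\begin{equation}\label{eq:inner}
 \eps\coloneqq K^{-1/3},\qquad T\coloneqq\eps^{-2}t,\qquad X\coloneqq\eps^{-3}x .
\end{equation}
In them, $\eps^{-1}u$ approaches the real root $\Cub(T,X)$ of
\begin{equation}\label{eq:cubic}
 X=T\,\Cub-\Cub^3,\qquad T\le0 .
\end{equation}

\subsection{Results}
We first state the main result at the shock time.
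Theorem~\ref{thm:main} gives the full version on $[t_0,0]$.

\begin{theorem}\label{thm:intro}
There is a continuous function $\mathcal{A}\colon\R\to\C$, vanishing at infinity and not identically zero, with the following property.
For any data satisfying \ref{H1}--\ref{H4}, there are phases $\alpha_j\in\R$ such that
\begin{multline*}
 v^K(0,x)-u(0,x)\\
 =2K^{-2/3}\sum_{j\text{ odd}}\sqrt{s_j\theta_j}\,
 \Re\Big[e^{i(Kx+\alpha_j)}\mathcal{A}\big(K^{1/3}s_j(x-x_j)\big)\Big]+o\big(K^{-2/3}\big)
\end{multline*}
as $K\to\infty$, locally uniformly for $x\in(0,2\pi)$.
\end{theorem}

So there is exactly one tyger at each resonant point of positive strain, and there are no others at this order.
In particular, \eqref{eq:laws} holds.

\begin{corollary}\label{cor:size}
There are universal constants $c_1,c_2>0$ such that the following holds.
Let $j$ be odd, and let $I$ be a closed interval centered at $x_j$ that contains no other zero of $\ui$. Then at $t=0$,
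\[
 \sup_I|v^K-u|\sim c_1\sqrt{s_j\theta_j}\,K^{-2/3},\qquad
 \int_I|v^K-u|^2\,dx\sim c_2\,\theta_j\,K^{-5/3}.
\]
\end{corollary}

The total energy of the tygers is thus the same for all normalized data, and its division among them depends only on the positions of the zeros.
We also obtain the sharp accuracy of the scheme.

\begin{corollary}\label{cor:rates}
Under \ref{H1}--\ref{H4}, as $K\to\infty$,
\[
 \sup_{t_0\le t\le0}\|v^K-u\|_{L^2}\asymp K^{-5/6},\qquad
 \sup_{t_0\le t\le0}\|v^K-u\|_{L^\infty}\asymp K^{-1/3}.
\]
\end{corollary}

\begin{remark}
Tygers are born on the time scale $K^{-2/3}$.
For $\delta>0$ and $t\le-K^{-2/3+\delta}$, the error is smaller than any power of $K$ by Proposition~\ref{prop:L2}.
By Theorem~\ref{thm:main}, the tygers have amplitude $\asymp K^{-2/3}$ at $t=TK^{-2/3}$ for every fixed $T\le0$.
\end{remark}

\begin{remark}
The problem is nonlinear at leading order near the origin, and we have no closed formula for $\mathcal{A}$.
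It is defined through the ancient solution of Section~\ref{sec:inner}.
\end{remark}

\subsection{Related works}

\subsubsection*{Tygers and thermalization}
The closest work is \cite{RFNM}, to which we owe the statement \eqref{eq:laws} and the resonance picture.
Venkataraman and Ray \cite{VR} studied the later collapse of tygers.
Methods for removing them were proposed in \cite{PNFS,MFNBR}.
These works are numerical or formal.

\subsubsection*{Regularized shock formation}
Matched expansions at the birth of a viscous shock appear in the book of Il'in \cite{Ilin}.
The results of \cite{CG} have been extended to systems in \cite{ACG} and past the shock time in \cite{WYZ}; see also \cite{BCS}.
For dispersive regularizations, Dubrovin \cite{Dubrovin} proposed a universal inner profile, which Claeys and Grava \cite{ClG} established for KdV.
All of these regularizations are local, and none produces a distant structure like a tyger.

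\subsubsection*{Toeplitz operators}
Our outer problem is governed by a self-adjoint Toeplitz operator.
We solve it by the classical Wiener--Hopf method.
The role of the sign changes of the symbol is familiar from Rosenblum's spectral theory \cite{Rosenblum}.

\subsection{Future directions}
Our results stop at the shock time.
The growth of tygers, and the eventual thermalization of \eqref{eq:trunc}, remain open.
Tygers are also seen in the truncated two-dimensional Euler equations \cite{RFNM}, where no self-similar inner profile is available.

\subsection{Organization}
Section~\ref{sec:overview} collects preliminaries and outlines the argument.
Section~\ref{sec:energy} contains the energy estimates.
We construct the inner solution in Section~\ref{sec:inner} and solve the outer problem in Section~\ref{sec:outer}.
The main theorem is proved in Section~\ref{sec:tygers}.
Appendix~\ref{sec:app} shows that the inner solution does radiate, so that $\mathcal{A}\not\equiv0$.

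\section{Proof overview}\label{sec:overview}

\subsection{Notation}
We abbreviate $v=v^K$ and $P=P_K$.
On $\TT$ or $\R$, we write $\|\cdot\|$ for the $L^2$ norm, $\ip fg=\int f\bar g$, and $D=-i\partial$.
The \emph{spectrum} of a function is the support of its Fourier transform, which on $\R$ is $\hat f(\kappa)=\int fe^{-i\kappa X}dX$.
The projection onto frequencies $k\le0$ is $\Pi_-$, and $\Pi_+=1-\Pi_-$.
For $x\in\TT$, $|x|$ denotes the distance to $0$. Let $\jp X=(1+X^2)^{1/2}$ and
\[
 \sigma\coloneqq1+|T|=1+\eps^{-2}|t| .
\]
An estimate containing $N$ holds for every $N$, with a constant that depends on $N$.
Constants never depend on $K$.
We write $O(\eps^\infty)$ for a quantity smaller than every power of $\eps$.

Fix smooth functions $\chi,m\colon\R\to[0,1]$.
The first is even, equals $1$ on $[-\frac12,\frac12]$, and is supported in $[-\frac34,\frac34]$.
The second vanishes on $(-\infty,0.8]$ and equals $1$ on $[0.9,\infty)$.

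We use Bernstein's inequality $\|f\|_\infty\lesssim K^{1/2}\|f\|$ for $f$ with spectrum in $[-K,K]$, and Agmon's inequality on an interval $I$:
\[
 \|f\|_{L^\infty(I)}^2\lesssim\|f\|_{L^2(I)}\|f'\|_{L^2(I)}+|I|^{-1}\|f\|_{L^2(I)}^2 .
\]
We also use two commutator bounds on $L^2$. If $p$ is Lipschitz, then on $\TT$,
\begin{equation}\label{eq:comm1}
 \|[p(D),\phi]\|\le\operatorname{Lip}(p)\sum_k|k|\,|\hat\phi(k)| .
\end{equation}
If $p$ is smooth and $p'$ has compact support, then on $\TT$ or $\R$,
\begin{equation}\label{eq:comm2}
 \|[p(D/K),\phi]\|\lesssim_p K^{-1}\|\phi'\|_\infty .
\end{equation}
The first is Young's inequality in frequency.
The second is Young's inequality in space, since $X\check p(X)$ is a Schwartz function.

\subsection{Inviscid structure}
As in \cite{CG}, we measure the distance to the singularity by $\dist\coloneqq(|t|+|x|^{2/3})^{1/2}$.
The following facts are standard; compare \cite[Section~3]{CG}.

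\begin{lemma}\label{lem:u}
On $[t_0,0]\times\TT$ minus the origin, $|\partial_x^lu|\lesssim_l\dist^{1-3l}$ for all $l\ge0$.
As $\eps\to0$, $\eps^{-1}u(\eps^2T,\eps^3X)\to\Cub(T,X)$ locally uniformly for $T\le0$.
Near $0$, the ratio $u_*(x)/x^{1/3}$ is a smooth function of $x^{1/3}$, and it equals $-1$ at $x=0$.
\end{lemma}

\begin{proof}
By \ref{H2}, $u$ is smooth away from the origin.
For small $x$, we invert $\ui$ and follow characteristics. By \ref{H3},
\[
 x=tu+\varpi(u),\qquad \varpi(u)=-u^3+O(u^4),
\]
with $\varpi$ smooth. This gives the last two claims.
It also gives $|t+\varpi'(u)|\asymp|t|+u^2\asymp\dist^2$.
Now $\partial_x=(t+\varpi'(u))^{-1}\partial_u$, and each $u$-derivative of $t+\varpi'(u)$ costs at most $\dist^{-1}$.
The first claim follows.
\end{proof}

A sharp truncation of $u$ has slowly decaying tails, so we compare $v$ with a smooth one. Let
\[
 \tilde u\coloneqq\chi(D/K)u,\qquad E\coloneqq\tfrac12\chi(D/K)(u^2)-\tfrac12\tilde u^2 .
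\]

\begin{lemma}\label{lem:smooth}
Let $\dist_\eps\coloneqq\dist+\eps$. For $t\in[t_0,0)$,
\begin{gather*}
 |\tilde u|\lesssim\dist_\eps,\qquad|\partial_x\tilde u|\lesssim\dist_\eps^{-2},\qquad|\partial_t\tilde u|\lesssim\dist_\eps^{-1},\\
 \eps^{-1}|\tilde u-u|+\eps^{-2}|E|+|\partial_tE|\lesssim(\eps/\dist_\eps)^N .
\end{gather*}
In particular, the left side of the last line has $L^2$ norm $O(\eps^{3/2}\sigma^{-N})$.
\end{lemma}

\begin{proof}
Let $\phi$ be one of $u$, $\partial_xu$, $\partial_tu$, $u^2$, $\partial_t(u^2)$.
Then $|\partial_x^l\phi|\lesssim\dist^{p-3l}$ with $p=1,-2,-1,2,0$, respectively.
The operator $\chi(D/K)$ is convolution with a Schwartz kernel at scale $\eps^3$, whose integral is $1$ and whose higher moments vanish.
Since $p>-3$, the singularity of $\dist^p$ is integrable, and $|\chi(D/K)\phi|\lesssim\eps^p$ where $\dist\le\eps$.
Where $\dist\ge\eps$, we Taylor expand $\phi$ on an interval of radius $c\,\dist^3$ and use the decay of the kernel outside it.
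This gives $|\chi(D/K)\phi-\phi|\lesssim\eps^p(\eps/\dist)^N$.
The pointwise claims follow from these two bounds.
For the last claim, note that $\dist_\eps/\eps\asymp\sigma^{1/2}+|X|^{1/3}$ for $|x|\le\pi$.
\end{proof}

\subsection{Strategy}
The rest of this section is formal.
In the coordinates \eqref{eq:inner}, the cutoff lies at wavenumber $1$.
We expect $\eps^{-1}v$ to converge to an ancient solution $U$ of the truncated equation on $\R$ that resembles $\Cub$ in the far field.
Compression drives energy toward wavenumber $1$, where it escapes to $|X|=\infty$ as a wave $2\Re[b(T)e^{iX}(iX)^{-2/3}]$.

Away from the origin, write $v-u\approx2\Re(e^{iKx}a)$. The envelope $a$ has only nonpositive frequencies, and
\[
 \partial_ta+iK\,\Pi_-(u_*a)\approx0 .
\]
Since $\partial_t$ has size $\eps^{-2}$ and $K=\eps^{-3}$, the second term dominates wherever $|u_*|\gg\eps$.
So $a$ nearly lies in the kernel of a Toeplitz operator.
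The kernel element that matches the inner wave has size $\eps^3$ and has poles at zeros of $u_*$.
The time derivative resolves each pole at the scale $|x-x_j|\approx\eps$.
The result is a packet of width $\eps$ and amplitude $\eps^2$, which is \eqref{eq:laws}.

Unlike \cite{CG}, we do not build expansions to high order.
We prove sharp a priori bounds, pass to the limit at each scale, and show that the limits are unique.

\section{The discrepancy}\label{sec:energy}

The discrepancy $w\coloneqq v-\tilde u$ has spectrum in $[-K,K]$ and solves
\begin{equation}\label{eq:w}
 \partial_tw+P\partial_x\big(\tilde uw+\tfrac12w^2-E\big)=0 .
\end{equation}
At time $t_0$, both $w$ and $\partial_tw$ are $O(\eps^\infty)$ in every Sobolev norm.
We argue for $t<0$; bounds that involve no time derivative extend to $t=0$ by continuity.

Every estimate below closes in the same way. Suppose $\mathcal{Y}\ge0$, $\mathcal{Y}(t_0)=O(\eps^\infty)$, and
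\begin{equation}\label{eq:Gronwall}
 \mathcal{Y}'\le C\eps^{-2}\sigma^{-1}\mathcal{Y}+C_N\eps^{\alpha-2}\sigma^{-N}\quad\text{for all }N .
\end{equation}
The integrating factor is the fixed power $\sigma^{C}$, and $\sigma\lesssim\eps^{-2}$.
Hence $\mathcal{Y}\lesssim\eps^\alpha\sigma^{-N}$ for all $N$.

\subsection{Energy estimates}

\begin{proposition}\label{prop:L2}
We have
\[
 \|w\|\lesssim\eps^{5/2}\sigma^{-N},\qquad\|w\|_\infty\lesssim\eps\sigma^{-N},\qquad\|\partial_tw\|\lesssim\eps^{1/2}\sigma^{-N}.
\]
\end{proposition}

\begin{proof}
Pairing \eqref{eq:w} with $w$ gives $\frac{d}{dt}\|w\|\le\frac12\|\partial_x\tilde u\|_\infty\|w\|+K\|E\|$.
By Lemma~\ref{lem:smooth}, this is \eqref{eq:Gronwall} with $\alpha=5/2$.
Bernstein's inequality gives the second bound, and also $\|\partial_xv\|_\infty\lesssim\eps^{-2}\sigma^{-1}$. Next,
\[
 \partial_t^2w+P\partial_x(v\,\partial_tw)=P\partial_x\big(\partial_tE-w\,\partial_t\tilde u\big).
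\]
The right side has norm $O(K\eps^{3/2}\sigma^{-N})$.
Pairing with $\partial_tw$ gives \eqref{eq:Gronwall} with $\alpha=1/2$.
\end{proof}

\subsection{The envelope}
We separate the frequencies near $\pm K$ from the bulk:
\begin{equation}\label{eq:split}
 a\coloneqq e^{-iKx}m(D/K)w,\qquad w=e^{iKx}a+e^{-iKx}\bar a+\wb .
\end{equation}
The spectrum of $a$ lies in $[-0.2K,0]$, and that of $\wb$ lies in $[-0.9K,0.9K]$.
Away from the origin, $a$ varies on the scale $\eps$ and $\wb$ is negligible.

\begin{proposition}\label{prop:env}
If $\omega\in C^\infty(\TT)$ is real and vanishes near $0$, then
\[
 \|\omega\,\partial_xa\|+K\|\omega\wb\|+\|\omega\,\partial_x\wb\|\lesssim_\omega\eps^{3/2}\sigma^{-N}.
\]
Consequently $\|\omega a\|_\infty\lesssim_\omega\eps^2\sigma^{-N}$ and $\|\omega\wb\|_\infty\lesssim_\omega\eps^3\sigma^{-N}$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the multiplier with symbol $(K-|k|)_+$, and let $y\coloneqq\omega\Lambda w$.
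Each of $e^{iKx}\partial_xa$, $K\wb$, and $\partial_x\wb$ has the form $p(D)\Lambda w$ with $|p|\lesssim1$ and $\operatorname{Lip}(p)\lesssim K^{-1}$.
So \eqref{eq:comm1} gives
\begin{equation}\label{eq:byy}
 \|\omega\,\partial_xa\|+K\|\omega\wb\|+\|\omega\,\partial_x\wb\|\lesssim\|y\|+\|w\| ,
\end{equation}
and it suffices to bound $y$.
Put $\mathcal{L}\coloneqq\Lambda\partial_x$. Its symbol is bounded by $K^2$ and has Lipschitz constant $K$.
Since $\Lambda P=\Lambda$,
\[
 \partial_ty=-\omega\mathcal{L}\big(\tilde uw+\tfrac12w^2-E\big).
\]
We write $\approx$ for equality up to $O(\eps^{-1/2}\sigma^{-N})$ in $L^2$.
This is the size of $K\|w\|$.

The functions $\omega E$ and $\omega(\tilde u-u)$ are $O(\eps^\infty)$, and $\omega u$ is smooth uniformly in $t$.
By \eqref{eq:comm1}, $\omega\mathcal{L}E\approx0$ and
\[
 \omega\mathcal{L}(\tilde uw)\approx\mathcal{L}(\omega uw)\approx\omega u\mathcal{L}w\approx u\,\partial_xy .
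\]
For the quadratic term, \eqref{eq:split} gives
\[
 w^2=\wb(2w-\wb)+2|a|^2+2\Re\big(e^{2iKx}a^2\big).
\]
The last term has spectrum in $\{|k|\ge1.6K\}$, so $\mathcal{L}$ annihilates it. Therefore
\[
 \omega\mathcal{L}(w^2)\approx\mathcal{L}\big(\omega\wb(2w-\wb)\big)+2\Lambda\big(\omega\,\partial_x|a|^2\big).
\]
By Bernstein's inequality, $w$, $\wb$, and $a$ are all $O(\eps\sigma^{-N})$ in $L^\infty$.
So by \eqref{eq:byy}, the right side has norm $O\big(K\eps\sigma^{-N}(\|y\|+\|w\|)\big)$.
Finally, $|\ip{u\,\partial_xy}{y}|\lesssim\|y\|^2$, because $\partial_xu$ is bounded on the support of $\omega$.
Thus $\|y\|$ satisfies \eqref{eq:Gronwall} with $\alpha=3/2$.
The $L^\infty$ bounds follow from Agmon's inequality.
\end{proof}

The bound on $\partial_tw$ puts $a$ close to the kernel of the Toeplitz operator with symbol $u_*$.

\begin{proposition}\label{prop:f}
The function $f\coloneqq\Pi_-(u_*a)$ satisfies $\|f\|\lesssim\eps^{7/2}\sigma^{-N}$.
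\end{proposition}

\begin{proof}
By \eqref{eq:w} and Proposition~\ref{prop:L2}, $\|P\partial_x(\tilde uw)\|\lesssim\eps^{1/2}\sigma^{-N}$.
Applying the multiplier $m(k/K)/(ik)$ gives $\|Pm(D/K)(\tilde uw)\|\lesssim\eps^{7/2}\sigma^{-N}$.
By \eqref{eq:comm2}, $\|[m(D/K),\tilde u]\|\lesssim\eps$.
So the same bound holds for $P(\tilde ue^{iKx}a)$.
This function equals $e^{iKx}\Pi_-(\tilde ua)$, because $\tilde ue^{iKx}a$ has only positive frequencies.
It remains to note that $|\partial_tu|\lesssim|t|^{-1/2}$, so $\|\tilde u-u_*\|_\infty\lesssim\eps\sigma^{1/2}$.
\end{proof}

\section{The inner solution}\label{sec:inner}

Let $\BL$ be the space of real functions in $L^2(\R)$ with spectrum in $[-1,1]$.
Let $\BL_*\subset\BL$ be the subspace on which $\|\jp X^{1/3}\Phi\|$ is finite.
Differentiation is bounded on both spaces, since it acts there as convolution with a Schwartz function.
The functions $\Phi\in\BL$ with $\hat\Phi\in C_c^\infty(-1,1)$ are dense in $\BL_*$: first dilate $\Phi$, then multiply it by a wide bump with narrow spectrum.
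In this section and the appendix, $P$ is the projection onto the frequencies $[-1,1]$.

\begin{definition}\label{def:ancient}
An \emph{ancient solution} is a function $U=\chi(D)\Cub+W$ on $(-\infty,0]\times\R$ such that $W$ is a Lipschitz curve in $\BL$, $\|W(T)\|\lesssim\sigma^{-N}$, and
\begin{equation}\label{eq:weak}
 \frac{d}{dT}\ip U\Phi=\frac12\ip{U^2}{\Phi'}\qquad\text{whenever }\hat\Phi\in C_c^\infty(-1,1).
\end{equation}
\end{definition}

The velocity is unbounded, so the difference of two solutions need not be an admissible test function, and energy can leak through wavenumber $1$.
The next lemma says that the leak is always outward.

\begin{lemma}\label{lem:diss}
Let $V\colon\R\to\R$ satisfy $XV(X)\le0$, $|V'|\le M$, and $|V|\lesssim\jp X^{1/3}$.
Suppose $Z,F\in\BL$ and $\ip F\Phi=\ip{VZ}{\Phi'}$ for all $\Phi\in\BL_*$.
Then $\ip FZ\le CM\|Z\|^2$ for a universal constant $C$.
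\end{lemma}

We postpone the proof and first draw the main consequence.

\begin{proposition}\label{prop:inner}
There is exactly one ancient solution $U$. As $K\to\infty$,
\[
 W^K(T,X)\coloneqq\eps^{-1}w(\eps^2T,\eps^3X)\to W(T,X),\qquad\eps^{-1}v(\eps^2T,\eps^3X)\to U(T,X),
\]
locally uniformly on $(-\infty,0]\times\R$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:L2}, $W^K$ and $\partial_TW^K$ are $O(\sigma^{-N})$ in $L^2(-\pi K,\pi K)$.
They have spectrum in $[-1,1]$, so $W^K$ and its first derivatives are uniformly bounded.
Any subsequence therefore has a further subsequence that converges locally uniformly.
Its limit $W$ is a Lipschitz curve in $\BL$ with $\|W\|\lesssim\sigma^{-N}$.
By Lemma~\ref{lem:u}, the rescaled $\tilde u$ converges to $\chi(D)\Cub$.
The rescaled $v$, viewed as a periodic function on $\R$, satisfies \eqref{eq:weak} exactly and is $O(\sigma^{1/2}+|X|^{1/3})$.
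By dominated convergence, $\chi(D)\Cub+W$ is an ancient solution.
It remains to prove uniqueness.

Let $U_1,U_2$ be ancient solutions and let $Z=U_1-U_2$.
Write $\frac12(U_1+U_2)=V+V_1$ with $V\coloneqq\Cub(T-1,\cdot)$.
Then $V$ satisfies the hypotheses of Lemma~\ref{lem:diss} with $M=\sigma^{-1}$.
Letting $\eps\to0$ in Lemma~\ref{lem:smooth}, and using Bernstein's inequality, we see that $V_1$ is bounded and $|\partial_XV_1|\lesssim\sigma^{-1}$.
By \eqref{eq:weak} and density, Lemma~\ref{lem:diss} applies for almost every $T$ with $F=\partial_TZ+P\partial_X(V_1Z)$. Hence
\[
 \frac12\frac{d}{dT}\|Z\|^2=\ip FZ-\frac12\int(\partial_XV_1)Z^2\lesssim\sigma^{-1}\|Z\|^2 .
\]
So $\sigma^C\|Z\|$ is nonincreasing for some $C$.
It tends to $0$ as $T\to-\infty$, and thus $Z=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:diss}]
For $0<\delta<\frac12$, let
\[
 c\coloneqq\frac{\sin\delta X}{\delta X},\qquad d\coloneqq\frac{1-\cos\delta X}{\delta X},\qquad\text{so that}\quad c-id=\int_0^1e^{-i\delta\eta X}\,d\eta .
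\]
Fix an even real $p\in C_c^\infty(\R)$ with $p(\kappa)^2=1/|\kappa|$ for $\frac12\le|\kappa|\le1$. We test with
\[
 \Phi\coloneqq cZ-d\,p(D)^2Z' .
\]
This multiplies the part of $Z$ with frequencies in $[\frac12,1]$ by $c-id$, which lowers frequencies by at most $\delta$.
It multiplies the part in $[-1,-\frac12]$ by $c+id$, which raises them by at most $\delta$.
The remaining frequencies move by at most $\delta$.
So $\Phi\in\BL$, and $\Phi\in\BL_*$ because $c$ and $d$ are $O(1/|X|)$.
Also, $\|\Phi\|\lesssim\|Z\|$ and $\Phi\to Z$ in $L^2$ as $\delta\to0$.

Integrating by parts,
\begin{multline*}
 \ip F\Phi=-\ip{V'Z}{\Phi}+\frac12\int(Vc)'Z^2\\
 +\int Vd\,\big(p(D)Z'\big)^2+\ip{[p(D),Vd]Z'}{p(D)Z'} .
\end{multline*}
The third term is nonpositive, since $Vd\le0$.
We have $|V|\le M|X|$ and $|Xc'|+|Xd'|\lesssim1$, so $(Vc)'$ and $(Vd)'$ are $O(M)$ uniformly in $\delta$.
By \eqref{eq:comm2}, the other three terms are $O(M\|Z\|^2)$. Now let $\delta\to0$.
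\end{proof}

\section{The outer solution}\label{sec:outer}

We now solve $\Pi_-(u_*a)=f$ for $a$.
We regard functions on $\TT$ as functions of $z=e^{ix}$.
Those with nonnegative frequencies extend to $|z|<1$, and those with nonpositive frequencies extend to $|z|>1$.

\subsection{Factorization}
Define $g$ on $(0,2\pi)$ by
\begin{equation}\label{eq:g}
 u_*=e^{g}\,\Big(2\sin\frac x2\Big)^{1/3}\prod_{l=1}^{2n-1}2\sin\frac{x-x_l}{2}.
\end{equation}
By Lemma~\ref{lem:u} and \ref{H4}, $g$ is real, extends to a H\"older function on $\TT$, and is smooth away from $x=0$. Moreover,
\begin{equation}\label{eq:g0}
 e^{g}\big|_{x=0}\cdot\prod_{l=1}^{2n-1}|1-z_l|=1 .
\end{equation}
Write $g=g_++g_-$, where $g_+$ has nonnegative frequencies and $g_-$ is its complex conjugate on $\TT$.
Conjugation preserves H\"older continuity of any exponent in $(0,1)$ \cite[Chapter~III]{Zygmund}.
So $g_\pm$ are continuous up to $\TT$, and they are smooth away from $x=0$.

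For $x\in(0,2\pi)$ we have the identities
\begin{gather*}
 \Big(2\sin\frac x2\Big)^{1/3}=e^{i(x-\pi)/2}(1-z^{-1})^{2/3}(1-z)^{-1/3},\\
 2\sin\frac{x-x_l}2=-ie^{i(x-x_l)/2}(1-z_l/z).
\end{gather*}
Hence $u_*=u_+u_-$, where for a constant $c$ of modulus one,
\[
 u_+\coloneqq c\,e^{g_+}(1-z)^{-1/3},\qquad
 u_-\coloneqq z^ne^{g_-}(1-z^{-1})^{2/3}\prod_{l=1}^{2n-1}(1-z_l/z).
\]
The function $1/u_+$ is bounded and analytic in $|z|<1$.
The function $z^{-n}u_-$ is bounded and analytic in $|z|>1$.

\begin{proposition}\label{prop:WH}
There is a polynomial $q(T,z)=\sum_{k=1}^nq_k(T)z^k$, with coefficients $O(\eps^3\sigma^{-N})$, such that
\begin{equation}\label{eq:WH}
 u_-a=q+\Pi_-(f/u_+).
\end{equation}
Moreover, for each $\delta>0$,
\begin{equation}\label{eq:WH2}
 u_*a=u_+q+f+O_\delta(\eps^{7/2}\sigma^{-N})\qquad\text{pointwise on }\{|x|\ge\delta\}.
\end{equation}
\end{proposition}

\begin{proof}
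Let $r\coloneqq\Pi_+(u_*a)$, so that $u_-a=r/u_++f/u_+$.
The left side has frequencies at most $n$, while $r/u_+$ has frequencies at least $1$.
So $q\coloneqq\Pi_+(u_-a)$ has the stated form, \eqref{eq:WH} holds, and
\[
 r=u_+q-u_+\Pi_+(f/u_+).
\]
Split $1/u_+=\phi_1+\phi_2$, with $\phi_1$ smooth and $\phi_2$ bounded and supported in $\{|x|\le\delta/2\}$.
Since $f$ has nonpositive frequencies, the $k$-th Fourier coefficient of $\Pi_+(\phi_1f)$ is $O(k^{-2}\|f\|)$.
On $\{|x|\ge\delta\}$, the function $\Pi_+(\phi_2f)$ is an integral of $f$ against a bounded kernel.
With Proposition~\ref{prop:f}, this proves \eqref{eq:WH2}.

To bound $q$, evaluate \eqref{eq:WH} at the $n$ points $z=e^\eps z_j$ with $j$ odd.
There $u_-=O(\eps)$.
By the Cauchy--Schwarz inequality, any $F$ with nonpositive frequencies satisfies $|F(z)|\lesssim\eps^{-1/2}\|F\|$ at these points.
Hence
\[
 |q(T,e^\eps z_j)|\lesssim\eps^{1/2}\|a\|+\eps^{-1/2}\|f\|\lesssim\eps^3\sigma^{-N}.
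\]
These $n$ values control the $n$ coefficients of $q$, uniformly for small $\eps$.
\end{proof}

\subsection{Matching}
The value of $q$ at $z=1$ is set by the inner solution. Let
\[
 c_*\coloneqq e^{g_-}\big|_{z=1}\cdot\prod_{l=1}^{2n-1}(1-z_l),\qquad
 b_L(T)\coloneqq\frac{L^{2/3}}{2\pi}\int_0^1m(\kappa)e^{-L(1-\kappa)}\hat W(T,\kappa)\,d\kappa .
\]

\begin{proposition}\label{prop:b}
The limit $b\coloneqq\lim_{L\to\infty}b_L$ exists uniformly on $(-\infty,0]$. It is continuous and $O(\sigma^{-N})$. For each $T\le0$,
\begin{equation}\label{eq:match}
 \eps^{-3}q(T,1)\to c_*\,b(T)\qquad\text{as }K\to\infty .
\end{equation}
If $b(T)=0$, then $\jp X^{1/3}m(D)W(T,\cdot)\in L^2(\R)$.
\end{proposition}

We call $b$ the \emph{radiation amplitude}.
It is determined by $U$, so it does not depend on the data.

\begin{proof}
Fix $L\ge1$ and evaluate \eqref{eq:WH} at $z=e^{L/K}$. As $K\to\infty$,
\[
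 u_-(z)=c_*L^{2/3}\eps^2\big(1+o(1)\big),\qquad q(T,z)=q(T,1)+o(\eps^3).
\]
Next, $\eps^{-1}a(z)=\int_{-\pi K}^{\pi K}W^Kp_K\,dX$, where
\[
 p_K(X)\coloneqq\frac1{2\pi K}\sum_{k\le K}m(k/K)e^{-L(1-k/K)}e^{-ikX/K}.
\]
These Riemann sums converge pointwise.
Summation by parts gives $|p_K|\lesssim_L\jp X^{-1}$ for $|X|\le\pi K$, so they converge in $L^2$.
With Proposition~\ref{prop:inner}, we obtain $L^{2/3}\eps^{-1}a(z)\to b_L(T)$.

Since $|1/u_+|\lesssim|x|^{1/3}$, Cauchy's formula gives
\[
 \big|\Pi_-(f/u_+)(z)\big|\lesssim\int_\TT\frac{|x|^{1/3}|f|}{|x|+L/K}\,dx\lesssim(K/L)^{1/6}\|f\|\lesssim\eps^3L^{-1/6}\sigma^{-N}.
\]
Altogether,
\[
 \limsup_{K\to\infty}\big|\eps^{-3}q(T,1)-c_*b_L(T)\big|\lesssim L^{-1/6}\sigma^{-N},
\]
with a constant independent of $L$ and $T$.
Each $b_L$ is continuous and $O(\sigma^{-N})$, so all claims but the last follow.

For the last claim, we use that $\Pi_-$ is bounded on $L^2(\TT,|x|^{\alpha}dx)$ when $|\alpha|<1$ \cite{HMW}.
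With $\alpha=-2/3$, this gives $\big\||x|^{-1/3}\Pi_-(f/u_+)\big\|\lesssim\|f\|$.
Near $0$ we have $|u_-|\asymp|x|^{2/3}$. So for fixed $R$ and large $K$, \eqref{eq:WH} yields
\begin{align*}
 \big\||X|^{1/3}m(D)W^K\big\|_{L^2(|X|\le R)}
 &=\eps^{-7/2}\big\||x|^{1/3}a\big\|_{L^2(|x|\le R\eps^3)}\\
 &\lesssim1+R^{1/6}\eps^{-3}\sup_{|x|\le R\eps^3}|q| .
\end{align*}
If $b(T)=0$, the last term tends to $0$ by \eqref{eq:match}.
Let $K\to\infty$ and then $R\to\infty$.
\end{proof}

\section{The tygers}\label{sec:tygers}

The universal tyger profile is
\begin{equation}\label{eq:A}
 A(T,Y)\coloneqq\int_0^\infty b(T-S)\,e^{-iSY}\,dS,\qquad T\le0,\ Y\in\R .
\end{equation}
For odd $j$, define
\begin{equation}\label{eq:kappa}
 \lambda_j\coloneqq ic_*z_ju_+(z_j)\,\mathcal{R}(z_j),\qquad
 \mathcal{R}(z)\coloneqq\prod_{\substack{l\text{ even}\\ l\ge2}}\frac{z-z_l}{1-z_l}.
\end{equation}

\begin{theorem}\label{thm:main}
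Assume \ref{H1}--\ref{H4} and fix $\delta>0$. Then
\[
 v^K(t,x)-u(t,x)=2\eps^2\sum_{j\text{ odd}}\Re\Big[\lambda_je^{iKx}A\Big(\frac t{\eps^2},\frac{s_j(x-x_j)}\eps\Big)\Big]+e^K(t,x),
\]
where, uniformly for $t\in[t_0,0]$,
\[
 \|e^K\|_{L^\infty(\delta,2\pi-\delta)}=o(\eps^2),\qquad\|e^K\|_{L^2(\delta,2\pi-\delta)}=o(\eps^{5/2}).
\]
Moreover, $|\lambda_j|^2=s_j\theta_j$ and $\sum_j\theta_j=1$. For every $T\le0$, $A(T,\cdot)\not\equiv0$.
\end{theorem}

Theorem~\ref{thm:intro} is the case $t=0$, with $\mathcal{A}=A(0,\cdot)$ and $\alpha_j=\arg\lambda_j$.

\begin{proof}[Proof of Corollary~\ref{cor:size}]
On $I$, only the $j$-th term contributes.
The wavelength of $e^{iKx}$ is much shorter than the width $\eps$ of its envelope.
So the first claim holds with $c_1=2\|\mathcal{A}\|_\infty$.
By Plancherel's theorem and the Riemann--Lebesgue lemma, the second holds with $c_2=4\pi\int_{-\infty}^0|b|^2$.
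\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rates}]
The upper bounds follow from Lemma~\ref{lem:smooth} and Proposition~\ref{prop:L2}.
At $t=0$, the rescaled error $\eps^{-1}(v-u)$ converges locally uniformly in $X$ to $U(0,X)+X^{1/3}$.
This limit is not zero, because $U(0,\cdot)$ is smooth. The lower bounds follow.
\end{proof}

\subsection{Resonant limits}
For $1\le j\le2n-1$, we magnify the envelope near $x_j$:
\[
 A_j^K(T,Y)\coloneqq\eps^{-2}a(\eps^2T,x_j+\eps Y).
\]

\begin{proposition}\label{prop:res}
As $K\to\infty$, locally uniformly on $(-\infty,0]\times\R$, we have $A_j^K\to0$ for even $j$ and $A_j^K\to\lambda_jA(T,s_jY)$ for odd $j$.
\end{proposition}

\begin{proof}
Let $F_j^K(T,Y)\coloneqq\eps^{-3}f(\eps^2T,x_j+\eps Y)$, and fix a small $\delta>0$.
By Propositions~\ref{prop:L2}--\ref{prop:f}, the functions
\[
 A_j^K,\qquad\partial_TA_j^K,\qquad\partial_YA_j^K,\qquad F_j^K
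\]
are $O(\sigma^{-N})$ in $L^2(|Y|\le\delta/\eps)$.
Given any subsequence, we may thus pass to a further one along which, for every $j$,
\begin{itemize}
\item $A_j^K\to A_j$ locally uniformly;
\item $\partial_TA_j^K\to\partial_TA_j$ and $F_j^K\to F_j$ weakly in $L^2_{\mathrm{loc}}$;
\item the coefficients of $\eps^{-3}q$ converge weakly-$*$ in $L^\infty_{\mathrm{loc}}$ to those of a polynomial $q^\infty(T,z)$.
\end{itemize}
Below we pair periodic functions with Schwartz functions of $Y$ over all of $\R$.
The region $|Y|>\delta/\eps$ contributes $O(\eps^\infty)$ to such pairings.
In particular, $A_j$, $\partial_TA_j$, and $F_j$ lie in $L^2(\R)$ and have spectrum in $(-\infty,0]$ for almost every $T$.

Dividing \eqref{eq:WH2} by $\eps^3$ and passing to the limit, we find
\begin{equation}\label{eq:stat}
 s_jYA_j=\rho_j(T)+F_j,\qquad\rho_j(T)\coloneqq u_+(z_j)\,q^\infty(T,z_j).
\end{equation}

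Next, take $\Phi$ with $\hat\Phi\in C_c^\infty(-\infty,0)$, and let $\Psi(x)\coloneqq e^{iKx}\Phi(Y)$ with $Y=(x-x_j)/\eps$.
For large $K$, the spectra of $\Psi$ and $Y\Psi$ lie in $(0.9K,K)$. So \eqref{eq:w} gives
\begin{equation}\label{eq:test}
 \eps\,\ip{\partial_TA_j^K}{\Phi}=\ip{\partial_tw}{\Psi}=\ip{\tilde uw+\tfrac12w^2-E}{\Psi'} .
\end{equation}
We simplify the right side, with errors that are $O(\eps^2)$ locally uniformly in $T$.
The term with $E$ is $O(\eps^\infty)$.
The term with $w^2$ is $O(K\|w\|^2)=O(\eps^2)$.
We may replace $\Psi'$ by $iK\Psi$, since the difference has norm $O(\eps^{-1/2})$.
Finally, $\tilde u=\eps s_jY+O(\eps^2(\sigma+Y^2))$, and this remainder contributes $O(K\eps^2\|w\|\eps^{1/2})=O(\eps^2)$.
What is left is $-i\eps s_j\ip{YA_j^K}{\Phi}$.
Dividing \eqref{eq:test} by $\eps$ and passing to the limit gives
\[
 \ip{\partial_TA_j+is_jYA_j}{\Phi}=0 .
\]
Since $\int\Phi=0$, \eqref{eq:stat} turns this into $\ip{\partial_TA_j+iF_j}{\Phi}=0$.
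Such $\Phi$ are dense among $L^2$ functions with spectrum in $(-\infty,0]$, so $\partial_TA_j+iF_j=0$.
Using \eqref{eq:stat} once more, $\partial_TA_j+is_jYA_j=i\rho_j$.
Both $A_j$ and $\rho_j$ are $O(\sigma^{-N})$, and therefore
\begin{equation}\label{eq:Aj}
 A_j(T,Y)=i\int_0^\infty\rho_j(T-S)\,e^{-is_jSY}\,dS .
\end{equation}

If $j$ is even, then $s_j<0$, and the right side of \eqref{eq:Aj} has spectrum in $[0,\infty)$.
The left side is in $L^2$ with spectrum in $(-\infty,0]$.
So $A_j=0$ and $\rho_j=0$.
Thus for almost every $T$, the polynomial $q^\infty/z$ has degree at most $n-1$ and vanishes at the $n-1$ points $z_2,z_4,\dots,z_{2n-2}$.
By \eqref{eq:match}, it equals $c_*b(T)$ at $z=1$. Hence
\[
 q^\infty(T,z)=c_*b(T)\,z\,\mathcal{R}(z).
\]
For odd $j$, this gives $i\rho_j=\lambda_jb$, and \eqref{eq:Aj} becomes $A_j=\lambda_jA(T,s_jY)$.
The limits do not depend on the subsequence, so the whole sequence converges.
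\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\delta$ is small.
By Lemma~\ref{lem:smooth} and Proposition~\ref{prop:env}, the difference between $v-u$ and $2\Re(e^{iKx}a)$ on $(\delta,2\pi-\delta)$ is $O(\eps^3)$ in $L^\infty$, and hence in $L^2$.
So it suffices to compare $a$ with $\eps^2\sum_j\lambda_jA(T,s_j(x-x_j)/\eps)$.
Both are $O(\eps^2\sigma^{-N})$ in $L^\infty$ and $O(\eps^{5/2}\sigma^{-N})$ in $L^2$.
We may therefore restrict $T$ to a compact interval.

For $R\ge1$, let $\Omega_R$ be the set of $x\in(\delta,2\pi-\delta)$ at distance at least $R\eps$ from every $x_j$.
On $\Omega_R$, $|u_*|\gtrsim\min_j|x-x_j|$. So \eqref{eq:WH2} gives
\[
 \|a\|_{L^2(\Omega_R)}\lesssim\eps^3(R\eps)^{-1/2}+\eps^{7/2}(R\eps)^{-1}\lesssim\eps^{5/2}R^{-1/2}.
\]
By Proposition~\ref{prop:env} and Agmon's inequality, $\|a\|_{L^\infty(\Omega_R)}\lesssim\eps^2R^{-1/4}$ for large $K$.
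The functions $b(T-\cdot)$ form a compact family in $L^1\cap L^2(0,\infty)$.
So the tails of $A(T,\cdot)$ are uniformly small in $L^\infty$ and in $L^2$.
On the complement of $\Omega_R$, Proposition~\ref{prop:res} applies.
Letting $K\to\infty$ and then $R\to\infty$ proves the bounds on $e^K$.

We next compute the coefficients. By \eqref{eq:g} and \eqref{eq:g0}, for odd $j$,
\begin{gather*}
 s_j=e^{g(x_j)}|1-z_j|^{1/3}\prod_{l\ge1,\,l\ne j}|z_j-z_l|,\\
 |u_+(z_j)|^2=e^{g(x_j)}|1-z_j|^{-2/3},\qquad|c_*|^2=\prod_{l\ge1}|1-z_l| .
\end{gather*}
Substituting in \eqref{eq:kappa} gives $|\lambda_j|^2=s_j\theta_j$.
Lagrange interpolation of $\mathcal{R}$ at the $n$ odd nodes yields
\[
 1=\mathcal{R}(1)=\sum_{j\text{ odd}}\mathcal{R}(z_j)\prod_{\substack{l\text{ odd}\\ l\ne j}}\frac{1-z_l}{z_j-z_l}.
\]
The $j$-th term has modulus $\theta_j$. To find its phase, note that
\[
 \frac{z_j-z_l}{1-z_l}=e^{ix_j/2}\,\frac{\sin\frac12(x_l-x_j)}{\sin\frac12x_l}.
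\]
The term has $n-1$ such factors in its numerator and $n-1$ in its denominator, and in each place $(j-1)/2$ of the sine ratios are negative.
So the term is positive, and $\sum_j\theta_j=1$.

Finally, by \eqref{eq:A}, $A(T,\cdot)\equiv0$ only if $b$ vanishes on $(-\infty,T]$.
Proposition~\ref{prop:nonzero} below excludes this.
\end{proof}

\appendix

\section{The radiation amplitude}\label{sec:app}

It remains to show that the inner solution radiates.
We work in the distant past, where $U-\Cub$ is exponentially small and the dynamics are nearly linear.
If there were no radiation, one component of $U-\Cub$ would be forced resonantly and would outgrow its a priori bound.

\begin{proposition}\label{prop:nonzero}
There is no $T_1\le0$ such that $b$ vanishes on $(-\infty,T_1]$.
\end{proposition}

Throughout, $\tau\coloneqq-T$ is large and
\[
 \mu\coloneqq(\tau/3)^{1/2},\qquad\ell\coloneqq2\mu^3,\qquad\text{so that}\quad d\ell/d\tau=\mu .
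\]
The complex singularities of $\Cub(T,\cdot)$ are at $X=\pm i\ell$.
From \eqref{eq:cubic}, on the real axis,
\[
 |\Cub|\lesssim\mu\jp{X/\ell}^{1/3},\qquad|\partial_X\Cub|\le\tau^{-1},\qquad|\partial_T\Cub|\lesssim\mu^{-1}.
\]

We first find the part of $\Cub$ that the truncation removes.
As in \cite{FF}, we use $\Cub$ as the variable of integration in the Fourier transform of $\partial_X\Cub$. For $\kappa>0$ this gives
\[
 \hat\Cub(T,\kappa)=2\pi i\,\kappa^{-1}(3\kappa)^{-1/3}\Ai\big(3^{-1/3}\tau\kappa^{2/3}\big).
\]
Recall that $\Ai(y)=\frac1{2\sqrt\pi}y^{-1/4}e^{-\frac23y^{3/2}}\big(1+O(y^{-3/2})\big)$ as $y\to\infty$, and that this expansion may be differentiated \cite[\S9.7]{DLMF}.
Hence for $\eta\ge0$,
\[
 \hat\Cub(T,1+\eta)=2\pi i\,\gamma\,e^{-\ell\eta}\,G(\eta),\qquad G(0)=1,\quad|G'|\lesssim1,
\]
where $\gamma(T)=C\tau^{-1/4}e^{-\ell}(1+o(1))$ for a constant $C>0$.
Let $h_+$ be the part of $\Cub$ with frequencies $\kappa>1$, and let $h\coloneqq2\Re h_+$.
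One integration by parts in $\eta$ gives
\begin{equation}\label{eq:h}
 h_+=i\gamma\,e^{iX}\,\frac{1+O(\ell^{-1})}{\ell-iX}.
\end{equation}
In particular, $\|h\|\lesssim\gamma\ell^{-1/2}$ and $\|\Cub h\|\lesssim\mu\gamma\ell^{-1/2}$.

\begin{lemma}\label{lem:sharp}
The difference $\Delta\coloneqq U-\Cub$ satisfies $\|\Delta\|\lesssim\gamma\ell^{-1/2}$ and $\|\Delta\|_\infty\lesssim\tau^{-N}$.
\end{lemma}

\begin{proof}
We have $\Delta=W+(\chi(D)-1)\Cub$, and the second term is exponentially small.
So $\Delta$ is $O(\tau^{-N})$ in $L^2$ and in $L^\infty$.
Let $Z\coloneqq\Delta+h$, which is a locally Lipschitz curve in $\BL$.
Since $\Cub$ solves \eqref{eq:Burgers}, \eqref{eq:weak} gives
\[
 \ip{\partial_TZ}{\Phi}=\ip{\Cub Z-\Cub h+\tfrac12\Delta^2}{\Phi'}\qquad\text{for }\Phi\in\BL_* .
\]
Apply Lemma~\ref{lem:diss} with $V=\Cub$, $M=\tau^{-1}$, and $F=\partial_TZ-P\partial_X(\Cub h-\frac12\Delta^2)$. We obtain
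\[
 \frac{d}{dT}\|Z\|\le\frac C\tau\|Z\|+\|\Cub h\|+\|\Delta\|_\infty\big(\|Z\|+\|h\|\big)\le\frac{C'}\tau\|Z\|+C'\mu\gamma\ell^{-1/2}.
\]
Integrate from $T=-\infty$, where $\|Z\|$ decays faster than any power.
Since $\gamma$ is a power of $\tau$ times $e^{-\ell}$ up to constants, and $d\ell=\mu\,d\tau$, we find $\|Z\|\lesssim\gamma\ell^{-1/2}$.
\end{proof}

The resonant component comes from the two complex roots of the cubic \eqref{eq:cubic}.
Consider the map $\zeta\mapsto X=-\tau\zeta-\zeta^3$ on the region
\[
 \Im\zeta>\big(\tau+3(\Re\zeta)^2\big)^{1/2}.
\]
It is a proper map onto the upper half-plane without critical points, so it is biholomorphic.
Let $\zeta_+(X)$ be its inverse, and let $\zeta_-(X)\coloneqq\overline{\zeta_+(\bar X)}$, which is analytic in the lower half-plane.
For real $X$, the three roots of the cubic are $\Cub$ and $\zeta_\pm$.
Evaluating $\zeta^3+\tau\zeta+X$ at $\zeta=-i\mu$ gives
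\[
 -(\Cub+i\mu)(\zeta_++i\mu)(\zeta_-+i\mu)=X-i\ell .
\]
We can write this as
\begin{equation}\label{eq:eig}
 (\Cub+i\mu)\varphi=\psi,\qquad\varphi\coloneqq-\frac{\zeta_-+i\mu}{X-i\ell},\qquad\psi\coloneqq\frac1{\zeta_++i\mu}.
\end{equation}
The function $\varphi$ is analytic in the lower half-plane and $\psi$ in the upper.
By scaling, in these half-planes,
\begin{equation}\label{eq:sizes}
 |\varphi|\lesssim\mu^{-2}\jp{|X|/\ell}^{-2/3},\qquad|\psi|\lesssim\mu^{-1}\jp{|X|/\ell}^{-1/3},
\end{equation}
and $|\varphi'|\lesssim\mu^{-2}\ell^{-1}\jp{X/\ell}^{-5/3}$ on the real axis.
So $\varphi\in L^2(\R)$ has spectrum in $(-\infty,0]$, and $\|\varphi\|\lesssim\mu^{-2}\ell^{1/2}$.
At $X=i\ell$ the roots are $-i\mu,-i\mu,2i\mu$. Thus
\begin{equation}\label{eq:psi}
 \psi(i\ell)=\frac1{3i\mu}\ne0 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:nonzero}]
Suppose $b$ vanishes on $(-\infty,T_1]$. Let
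\[
 \env\coloneqq e^{-iX}m(D)\Delta=e^{-iX}m(D)(W-\Cub).
\]
Here we used that $m\chi=0$.
The function $m(D)\Cub$ is Schwartz.
So by Proposition~\ref{prop:b}, $\jp X^{1/3}\env\in L^2$ for $T<T_1$.
The same holds for $\partial_X\env$, since $m(D)W$ has bounded spectrum.

By \eqref{eq:weak}, the distribution $\partial_T\Delta+\partial_X(\Cub\Delta+\frac12\Delta^2)$ has no spectrum in $(-1,1)$.
Applying $m(D)$, we see that for almost every $T<T_1$,
\begin{equation}\label{eq:G}
 e^{iX}\partial_T\env+\partial_X\big(e^{iX}\Cub\env\big)+\partial_X\Big([m(D),\Cub]\Delta+\tfrac12m(D)\Delta^2\Big)
\end{equation}
has spectrum in $[1,\infty)$.
Each term of \eqref{eq:G} is in $L^2$. For the second term, this is where we use $b=0$.

Fix $S\ge1$, let $T_0\to-\infty$, and freeze $\mu$, $\ell$, $\varphi$, and $\psi$ at their values at $T_0$.
Consider times $T\in[T_0-S/\mu,T_0]$. On this interval,
\begin{gather*}
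 \gamma(T)=\gamma(T_0)e^{\mu(T-T_0)}\big(1+o(1)\big),\\
 \ell(T)=\ell+O(S),\qquad\|\Cub(T)-\Cub(T_0)\|_\infty\lesssim S\mu^{-2}.
\end{gather*}
Let $I(T)\coloneqq\ip{\env(T)}{\varphi}$. By Lemma~\ref{lem:sharp},
\begin{equation}\label{eq:Ibound}
 |I(T)|\le\|\Delta\|\,\|\varphi\|\le C_0\,\gamma(T)\mu^{-2}
\end{equation}
once $|T_0|$ is large, with $C_0$ independent of $S$.

The function $e^{iX}\varphi$ has spectrum in $(-\infty,1]$, so it is orthogonal to \eqref{eq:G}.
We have $\|[m(D),\Cub]\|\lesssim\mu^{-2}$ by \eqref{eq:comm2}, $\|\Delta\|_\infty\lesssim\mu^{-2}$, and $\|\Cub\varphi'\|\lesssim\mu^{-4}\ell^{1/2}$.
Integrating by parts, we obtain
\[
 I'+i\ip{\Cub(T_0)\env}{\varphi}=O_S\big(\gamma(T)\mu^{-4}\big).
\]
By \eqref{eq:eig}, this becomes
\begin{equation}\label{eq:I}
 I'-\mu I=-i\ip{\env}{\psi}+O_S\big(\gamma(T)\mu^{-4}\big).
\end{equation}

To evaluate $\ip\env\psi$, write $\env=\env_--e^{-iX}h_+$.
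Then $\env_-$ has spectrum in $(-\infty,0]$, and $\jp X^{1/3}\env_-\in L^2$.
For $\delta>0$, the function $\psi/(1-i\delta X)$ is in $L^2$ with spectrum in $[0,\infty)$, so it is orthogonal to $\env_-$.
By \eqref{eq:sizes}, $\env_-\bar\psi$ is integrable.
Letting $\delta\to0$ gives $\ip{\env_-}{\psi}=0$.
For the other part, we use \eqref{eq:h}, the residue theorem, and \eqref{eq:psi}:
\[
 \ip\env\psi=-i\gamma(T)\Big(2\pi\overline{\psi(i\ell)}+O_S(\ell^{-1}\mu^{-1})\Big)=\frac{2\pi\gamma(T)}{3\mu}\big(1+o(1)\big).
\]
So \eqref{eq:I} reads
\[
 \frac{d}{dT}\Big[e^{-\mu(T-T_0)}I\Big]=-\frac{2\pi i\,\gamma(T_0)}{3\mu}\big(1+o(1)\big).
\]
Integrate over $[T_0-S/\mu,T_0]$ and bound both endpoint values by \eqref{eq:Ibound}.
In the limit $T_0\to-\infty$, we find $2\pi S/3\le2C_0$.
Since $S$ is arbitrary, this is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACG} J. Anderson, S. Chaturvedi, and C. Graham, \emph{Shock formation in 1D conservation laws, I: Inviscid structure} and \emph{II: Vanishing viscosity}, preprints (2025).

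\bibitem{BT} C. Bardos and E. Tadmor, \emph{Stability and spectral convergence of Fourier method for nonlinear problems: on the shortcomings of the 2/3 de-aliasing method}, Numer. Math. \textbf{129} (2015), 749--782.

\bibitem{BCS} A. Bressan, L. Caravenna, and W. Shen, \emph{Local asymptotic patterns for viscous approximations of conservation laws}, arXiv:2605.00189.

\bibitem{CG} S. Chaturvedi and C. Graham, \emph{The inviscid limit of viscous Burgers at nondegenerate shock formation}, arXiv:2204.01170.

\bibitem{ClG} T. Claeys and T. Grava, \emph{Universality of the break-up profile for the KdV equation in the small dispersion limit using the Riemann--Hilbert approach}, Comm. Math. Phys. \textbf{286} (2009), 979--1009.

\bibitem{Dubrovin} B. Dubrovin, \emph{On Hamiltonian perturbations of hyperbolic systems of conservation laws, II: Universality of critical behaviour}, Comm. Math. Phys. \textbf{267} (2006), 117--139.

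\bibitem{FF} J.-D. Fournier and U. Frisch, \emph{L'\'equation de Burgers d\'eterministe et statistique}, J. M\'ec. Th\'eor. Appl. \textbf{2} (1983), 699--750.

\bibitem{HMW} R. Hunt, B. Muckenhoupt, and R. Wheeden, \emph{Weighted norm inequalities for the conjugate function and Hilbert transform}, Trans. Amer. Math. Soc. \textbf{176} (1973), 227--251.

\bibitem{Ilin} A. M. Il'in, \emph{Matching of Asymptotic Expansions of Solutions of Boundary Value Problems}, Amer. Math. Soc., 1992.

\bibitem{Lee} T. D. Lee, \emph{On some statistical properties of hydrodynamical and magneto-hydrodynamical fields}, Quart. Appl. Math. \textbf{10} (1952), 69--74.

\bibitem{MT} A. J. Majda and I. Timofeyev, \emph{Remarkable statistical behavior for truncated Burgers--Hopf dynamics}, Proc. Natl. Acad. Sci. USA \textbf{97} (2000), 12413--12417.

\bibitem{MFNBR} S. D. Murugan, U. Frisch, S. Nazarenko, N. Besse, and S. S. Ray, \emph{Suppressing thermalization and constructing weak solutions in truncated inviscid equations of hydrodynamics: Lessons from the Burgers equation}, Phys. Rev. Research \textbf{2} (2020), 033202.

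\bibitem{DLMF} F. W. J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge Univ. Press, 2010.

\bibitem{PNFS} R. M. Pereira, R. Nguyen van yen, M. Farge, and K. Schneider, \emph{Wavelet methods to eliminate resonances in the Galerkin-truncated Burgers and Euler equations}, Phys. Rev. E \textbf{87} (2013), 033017.

\bibitem{RFNM} S. S. Ray, U. Frisch, S. Nazarenko, and T. Matsumoto, \emph{Resonance phenomenon for the Galerkin-truncated Burgers and Euler equations}, Phys. Rev. E \textbf{84} (2011), 016301.

\bibitem{Rosenblum} M. Rosenblum, \emph{A concrete spectral theory for self-adjoint Toeplitz operators}, Amer. J. Math. \textbf{87} (1965), 709--718.

\bibitem{Tadmor} E. Tadmor, \emph{Convergence of spectral methods for nonlinear conservation laws}, SIAM J. Numer. Anal. \textbf{26} (1989), 30--44.

\bibitem{VR} D. Venkataraman and S. S. Ray, \emph{The onset of thermalization in finite-dimensional equations of hydrodynamics: insights from the Burgers equation}, Proc. R. Soc. A \textbf{473} (2017), 20160585.

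\bibitem{WYZ} C. Wang, Y. Yang, and Z. Zhang, \emph{The inviscid limit of viscous Burgers through shock formation and development}, arXiv:2610.16420.

\bibitem{Zygmund} A. Zygmund, \emph{Trigonometric Series}, Vol.~I, 2nd ed., Cambridge Univ. Press, 1959.

\end{thebibliography}

\end{document}
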